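\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Rev}{\mathsf{Rev}}
\newcommand{\Prof}{\mathsf{Prof}}
\newcommand{\spr}{\mathsf{spr}}
\newcommand{\viol}{\mathsf{viol}}
\newcommand{\uns}{\mathsf{uns}}
\newcommand{\poly}{\mathrm{poly}}

\title{Sample complexity of dominant-strategy auctions \\ in the small noise regime}
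\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of samples needed to learn a nearly revenue-optimal auction for $n$ additive bidders with independent values for $m$ items. Gonczarowski and Weinberg proved that polynomially many samples suffice if truthful bidding only has to be an approximately dominant strategy, and left open whether it can be made exactly dominant. We show that it cannot: with $n=O(m)$ bidders, learning an exactly dominant-strategy auction whose revenue is within an inverse polynomial of the best such auction requires $2^{\Omega(m)}$ samples, even when randomized auctions are allowed. The bound persists when the values are perturbed by Gaussian noise of size $\sigma\le 2^{-Cm}$. In the other direction, we show that under noise of size $\sigma$ a number of samples polynomial in $1/\sigma$ and the other parameters always suffices. The cost of exact truthfulness is therefore a power of the inverse noise level.
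\end{abstract}

\section{Introduction: learning auctions}

The theory of optimal auctions~\cite{Mye81} assumes that the seller knows the distribution of the bidders' values. In practice she has samples, and a basic question is how many she needs~\cite{CR14}. For a single item the answer is known up to logarithms~\cite{GHZ19}. For several items with correlated values, exponentially many samples are necessary even with one bidder~\cite{DHN14}. The standard multi-item model therefore has $n$ additive bidders and $m$ items, with the $nm$ values drawn independently from distributions on $[0,1]$. We call their joint law $D$ a \emph{product prior}.

The benchmark of this paper is
\[
\OPT(D)=\sup_M \Rev(M,D),
\]
where $M$ ranges over the randomized mechanisms that are individually rational (IR) and dominant-strategy incentive compatible (DSIC). A constant fraction of it can be learned from polynomially many samples~\cite{MR16,CD17}. Nearly all of it can be learned if we accept an $\eta$-DSIC mechanism, in which a bidder may gain up to $\eta$ by lying.

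\begin{proposition}[{\cite[Theorem 11]{GW21}}]\label{prop:GW}
For all $\eta,\delta>0$, there is an algorithm which, given $\poly(n,m,1/\eta,\log(1/\delta))$ samples from a product prior $D$, returns with probability at least $1-\delta$ an IR and $\eta$-DSIC mechanism of revenue at least $\OPT(D)-\eta$.
\end{proposition}

\noindent
Gonczarowski and Weinberg obtain exact truthfulness for one bidder and for one item. In the discussion following their Open Problem~2, they raise the possibility of strengthening Proposition~\ref{prop:GW} so that the learned mechanism is exactly DSIC in general. The multi-bidder mechanisms later learned for structured correlated priors are also only approximately truthful~\cite{BCD20}. The known ways of passing from approximate to exact truthfulness concern a single bidder (Nisan's discounting argument; see~\cite{GW21,HN25}) or Bayesian incentives~\cite{DW12,RW15,COVZ21}. Recent work on optimal DSIC revenue treats certificates and computation for a known prior~\cite{JPW26,LLW26}. To our knowledge, no superpolynomial sample lower bound was known for product priors.

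Our main result is that the strengthening is false, already in the standard additive model. There are instances with $n=O(m)$ on which every learner of exactly DSIC mechanisms needs
\[
2^{\Omega(m)} \text{ samples to reach revenue } \OPT(D)-m^{-C}.
\]
The benchmark here is itself exactly DSIC. The result is thus about information, and would not follow from a gap between the exact and approximate optima.

Our approach comes from the work of Ding and Niles-Weed on Gaussian-smoothed optimal transport~\cite{DNW22}. Building on Rochet's link between truthfulness and cyclical monotonicity~\cite{Roc87}, they show that an assignment which is \emph{strongly implementable}, meaning that it has a positive margin, survives all perturbations below a threshold, whereas one with a tight cycle survives none. We put both behaviors into one auction. The types of one bidder fall into exponentially many classes. Between classes there is a margin, so a seller who knows the prior can treat each class separately. Within a class the constraints are nearly tight, and a chain of them forces a price to within an exponentially small distance of one atom of the prior. A learner has seen almost none of these atoms.

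The same point of view describes the effect of noise. Let $D_\sigma$ be the prior obtained by replacing each value $v$, independently, by a draw from $\sN(v,\sigma^2)$ conditioned on $[0,1]$, and put $D_0=D$. Strong implementability shows that the lower bound survives while $\sigma$ is exponentially small. For larger $\sigma$, we show that smoothing the bidders' utility functions turns the mechanism of Proposition~\ref{prop:GW} into an exactly DSIC one. Table~\ref{tab:1} collects the results.

Our lower bound uses a growing number of bidders and an error $m^{-C}$ with a large exponent. We do not know the sample complexity for a fixed number of bidders, or for constant error.

\begin{table}[t]
\centering
\begin{tabular}{c|c|c|c}
\hline
Incentives & Product prior & Samples for error $\eps$ & Reference\\
\hline\hline
$\eps$-DSIC & arbitrary & $\poly(n,m,1/\eps)$ & \cite{GW21}\\
\hline
DSIC & $n=1$ or $m=1$ & $\poly(n,m,1/\eps)$ & \cite{GW21}\\
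\hline
DSIC & $D_\sigma$, $0\le\sigma\le 2^{-Cm}$ & at least $2^{\Omega(m)}$ for $\eps=m^{-C}$ & Theorem~\ref{thm:lower}\\
\hline
DSIC & $D_\sigma$, $0<\sigma\le1$ & $\poly(n,m,1/\eps,1/\sigma)$ & Theorem~\ref{thm:upper}\\
\hline
\end{tabular}
\caption{Sample complexity of learning a nearly optimal auction.}
\label{tab:1}
\end{table}

\section{Incentive compatibility and strong implementability}

A mechanism maps a profile $v=(v_1,\dots,v_n)\in([0,1]^m)^n$ measurably to allocation probabilities $x_i(v)\in[0,1]^m$ and expected payments $p_i(v)\in\RR$, with $\sum_i x_{ie}(v)\le1$ for each item $e$. Its revenue is $\EE\sum_ip_i$. Put $u_i(v)=\la v_i,x_i(v)\ra-p_i(v)$. The mechanism is IR if $u_i\ge0$, and $\eta$-DSIC if
\[
u_i(v)\ge\la v_i,x_i(v_i',v_{-i})\ra-p_i(v_i',v_{-i})-\eta\qquad\text{for all } i,v,v_i'.
\]
DSIC means $\eta=0$. The pairs $(x_i,p_i)$ available to bidder $i$ for fixed $v_{-i}$ are his \emph{options}. Adding two DSIC constraints gives the shortest instance of cyclical monotonicity:
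\begin{equation}\label{eq:mono}
\la x_i(v_i,v_{-i})-x_i(v_i',v_{-i}),\,v_i-v_i'\ra\ge0.
\end{equation}
Throughout, $C$ and $O(\cdot)$ denote absolute constants.

\begin{remark}\label{rem:basic}
We use two standard facts.

(a) A DSIC and IR mechanism with finitely many values, defined on a product $\prod_iS_i$ of sets of types, extends to all profiles. Bidder $i$ gets nothing and pays nothing if some other bidder $i'$ reports outside $S_{i'}$. If only his own report is outside, he takes his best option or abstains.

(b) Replacing $p_i(v)$ by $p_i(v)-p_i(0,v_{-i})$ in a DSIC and IR mechanism preserves both properties, lowers no payment, and makes all payments nonnegative. The total payment then lies in $[0,m]$.
\end{remark}

The next definition is that of~\cite{DNW22} with a quadratic residual, written for mechanisms. A closely related notion is the strong truthfulness of~\cite{FKKV13}.

\begin{definition}
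A mechanism is \emph{$\gamma$-strongly implementable} if a bidder of type $v_i$ always loses at least $\gamma\|v_i-v_i'\|_2^2$ by reporting $v_i'$.
\end{definition}

\noindent
On a finite support this margin can be bought cheaply, and it makes the optimal revenue insensitive to small noise.

\begin{proposition}\label{prop:robust}
Let $D$ be a finitely supported product prior in which distinct atoms of each marginal are at least $\varrho\le1$ apart. For $0<\sigma\le1/9$,
\[
|\OPT(D_\sigma)-\OPT(D)|\le Cnm^2\left(\sqrt\sigma/\varrho^2+e^{-1/(2\sigma)}\right).
\]
\end{proposition}

It is convenient to build our instances in a more flexible model.

\begin{definition}
In a \emph{market}, each bidder $i$ is eligible for some of the items. For each such item $e$ there is a finitely supported real value $v_{ie}$ and a constant \emph{bonus} $b_{ie}$, and all values are independent. A \emph{mechanism for the market} is defined on the support, is DSIC and IR there, and allocates items only to eligible bidders. Its profit is
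\[
\Prof=\EE\Big[\sum_ip_i+\sum_{i,e}b_{ie}x_{ie}\Big].
\]
The market has \emph{size} at most $H$ if $\sum_{i,e}(|v_{ie}|+|b_{ie}|)\le H$ always. By IR, the profit is then at most $H$.
\end{definition}

\begin{lemma}\label{lem:normal}
Given a market of size at most $H$ with $m$ items, let $D$ be the product prior with values $(v_{ie}+b_{ie}+H)/(2H)$ for eligible pairs, value $0$ for the other pairs, and one more bidder who values each item at $1/2$. Then $\OPT(D)=(\sup\Prof+mH)/(2H)$.
\end{lemma}

We will need to force a bidder to receive equal amounts of several items, regardless of his own report. For a group $G$ of items for which bidder $i$ is eligible, define the \emph{spread}
\[
\spr_{i,G}(v)=\max_{v_i'}\max_{e\in G}x_{ie}(v_i',v_{-i})-\min_{e\in G}x_{ie}(v)\ \ge 0.
\]
The following lemma shows that rare high values act as a penalty on the spread.

\begin{lemma}\label{lem:tie}
Consider a market of size at most $H$, a set $I$ of bidders, and pairwise disjoint groups $(G_i)_{i\in I}$ with $k$ items in total. Let $\Lambda\ge H$, $\theta\le1/(2k)$ and $\Delta=4\Lambda/\theta^2$. Form a new market by adding $\Delta\xi_{ie}$ to $v_{ie}$ for $i\in I$ and $e\in G_i$, with independent $\xi_{ie}\sim\mathrm{Bernoulli}(\theta)$, and adding to $b_{ie}$ the number $c_i$ given by
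\begin{equation}\label{eq:ci}
|G_i|\,c_i\,(1-\theta)^{|G_i|}=\Delta\big(1-(1-\theta)^{|G_i|}\big).
\end{equation}
Put $K=\sum_{i\in I}|G_i|c_i$ and $\Omega=\{\xi=0\}$.
\begin{itemize}
\item[(a)] If a mechanism for the new market has profit at least $K+V$, where $|V|\le H$, then its restriction to $\Omega$ is a mechanism for the old market with
\[
\Prof-\Lambda\sum_{i\in I}\EE\,\spr_{i,G_i}\ge V-6k\theta H.
\]
\item[(b)] Let $M$ be a mechanism for the old market with $\sum_i|p_i|\le H$. Assume one of the following.
\begin{itemize}
\item[(b1)] $I=\{i\}$, and $M$ gives $i$ at most $1/2$ of each item of $G_i$. We are also given a \emph{fallback} rule that ignores the report of $i$, gives him all of $G_i$, and is DSIC and IR for the others, whose absolute payments sum to at most $H$.
\item[(b2)] The members of $I$ have all values $0$ and pay nothing in $M$. The fallback gives nothing to the other bidders and charges them nothing.
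\end{itemize}
Then the new market has a mechanism that equals $M$ on $\Omega$, follows the fallback off $\Omega$, has payments $O(H+\Delta)$, and has profit at least
\[
K+\Prof(M)-7k\theta H-K\,\PP(\spr_{i,G_i}>0\text{ in $M$ for some }i\in I).
\]
\end{itemize}
\end{lemma}

\noindent
Two-point values have been used to control optimal mechanisms in~\cite{DDT14,Yao17}, and part (a) is proved by a flow argument in the sense of~\cite{CDW16}. The results of this section are proved in Section~\ref{sec:aux}.

\section{Case I: exponentially small noise}

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that for every sufficiently large integer $J$ there are $n\le CJ$ and $J\le m\le CJ$ with the following property. Let $0\le\sigma\le2^{-CJ}$. For every algorithm that maps at most $2^{J/2}$ samples to a DSIC and IR mechanism $M$, there is a finitely supported product prior $D$ such that, on samples from $D_\sigma$,
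\[
\Rev(M,D_\sigma)\le\OPT(D_\sigma)-J^{-C}
\]
with probability at least $0.99$.
\end{theorem}

We first build a market with two bidders in which the unknown part of the prior matters, provided the mechanism nearly obeys some side conditions. Lemma~\ref{lem:tie} then enforces those conditions. Throughout,
\[
r=J^{-2},\qquad q=J^8.
\]

\paragraph{The unknown atoms.}
Let $\ell_i=100^{-J-i}$, and put $\omega(b)=\sum_{i=1}^{J+1}(b_i-\frac12)\ell_i$ for $b\in\{0,1\}^{J+1}$. These points lie in $[-\zeta,\zeta]$, where $\zeta=\omega(1,\dots,1)$ is exponentially small. Let $\nu_*$ be uniform on all of them. A \emph{tag} is a string $t\in\{0,1\}^J$. For a function $\beta$ from tags to $\{0,1\}$ with $\beta(0,\dots,0)=0$ and $\beta(1,\dots,1)=1$, let $\nu_\beta$ be uniform on the points
\[
z_t=\omega(t,\beta(t)).
\]
In particular $\pm\zeta$ are atoms of $\nu_\beta$.

A \emph{test} is a pair $j=(\mu_j,o_j)$ with $o_j\in\{0,1\}$ and $\mu_j=\pm r(4/5)^k$, where $k$ runs from $0$ to the first integer with $r(4/5)^k\le\ell_{J+1}/3$. There are $O(J)$ tests. The tag $t$ \emph{blocks} a number $\mu$ if
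\[
(2t_i-1)\mu\in[0.49\,\ell_i,\ 1.02\,\ell_i]\quad\text{for some } i\le J.
\]
For a \emph{flag} $f\in\{0,1\}$, let $a_j(t,f)=1$ if $f=o_j$ and $t$ does not block $\mu_j$, and let $a_j(t,f)=2$ otherwise. This depends on $t$ through at most one digit, whose index we call $i(j)$.

Think of $w+a_j(t,f)\mu_j$ as a score of the pair $(w,j)$, so that the two flags give two orderings of such pairs. On the atoms of $\nu_\beta$, the two orderings have a common cut at $z_t$. On the atoms of $\nu_*$, one can descend from top to bottom while going up in one of the orderings at every step.

\begin{lemma}\label{lem:chain}
There is $L=O(J)$ such that the following hold for every tag $t$.
\begin{itemize}
\item[(a)] For all $\beta$, $t'$ and $j$, the sign of $z_{t'}+a_j(t,f)\mu_j-z_t$ does not depend on $f$.
\item[(b)] There are pairs $(w_k,j_k)$, $0\le k\le L$, with $\mu_{j_0}\in[r/3,r]$ and $\mu_{j_L}\in[-r,-r/3]$, such that for $k<L$ and $f=k\bmod2$,
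\[
\big(w_{k+1}+a_{j_{k+1}}(t,f)\mu_{j_{k+1}}\big)-\big(w_k+a_{j_k}(t,f)\mu_{j_k}\big)
\ge\frac{|w_{k+1}-w_k|+|\mu_{j_k}|+|\mu_{j_{k+1}}|}{132}.
\]
Each $w_k$ has the form $\omega(t',b)$, where $t'$ differs from $t$ in at most one digit.
\end{itemize}
\end{lemma}

\paragraph{The core market.}
The market depends on a law $\nu$, which is $\nu_*$ or some $\nu_\beta$, and on a number $\alpha\le q^{-10}$ to be chosen later. Bidder 1 has type $s$ and allocation $x$. He is eligible for items $0,A,B$ and for three items $j,j^+,j^-$ per test. Each of his values is the usual one except with the probabilities listed.
\begin{center}
\begin{tabular}{c|c|l}
Item & Usual value & Other values\\
\hline
$0$ & $1$ & $-1$ with probability $1/q$; a draw from $\nu$ with probability $\alpha$\\
$A$ & $0$ & $2$ and $-2$, each with probability $1/q$\\
$B$ & $1-\zeta$ & $0$ and $-(1-\zeta)$, each with probability $1/q$\\
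$j$ & $0$ & $\mu_j$ with probability $\alpha^3$\\
$j^+,j^-$ & $0$ & $1/r$ with probability $1/q$
\end{tabular}
\end{center}
In addition, each of the items $0,j,j^\pm$ takes each of the four \emph{extreme} values $\pm2/r,\pm4/r$ with probability $\alpha^6$. We write $\lambda=x_0$. Item $0$ carries the bonus $1$, and there are no other bonuses.

Bidder 2 has type $c$ and allocation $y$. He is eligible for $A$, $B$ and for further items $A',B',E,F,T_1,\dots,T_J$. His values are
\[
c_{T_i}=(2t_i-1)q^7,\qquad c_F=(2f-1)q^5,\qquad c_E=-q^5,\qquad c_{A'}=c_{B'}=0,
\]
for a uniform tag $t$ and flag $f$. Each of $c_A$ and $c_B$ equals $0$ with probability $q^{-6}$. Otherwise $c_A=q^8$, and $c_B=q^8+\tau q^6$ with $\tau$ uniform on $\{0,\dots,L\}$.

There are three kinds of side conditions. The first asks that the spreads $\spr_A$ and $\spr_B$ of bidder 2 on the groups $\{A,A'\}$ and $\{B,B'\}$ be small. The second asks the same of the unsold amount $\uns=2-x_A-x_B-y_A-y_B$. The third consists of the following linear inequalities, for all tests $j$, tags $t'$ and flags $f'$:
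\begin{gather}
\lambda\le x_j\le2\lambda,\qquad 2\lambda-x_{j^-}\le x_j\le\lambda+x_{j^+},\label{eq:C1}\\
|y_{T_{i(j)}}-t'_{i(j)}|+|y_F-f'|+y_E\ \ge\
\begin{cases}x_{j^+}&\text{if }a_j(t',f')=1,\\ x_{j^-}&\text{if }a_j(t',f')=2,\end{cases}\label{eq:C2}\\
\tfrac12-\lambda\le y_{A'}\le\tfrac12-\lambda+y_E,\qquad \lambda\le y_{B'}\le\lambda+y_E.\label{eq:C3}
\end{gather}
There are $O(J)$ distinct inequalities, and none involves the shared items $A,B$. Let $\viol$ be the sum of the amounts by which they fail.

Call $s$ \emph{regular} if it has no extreme value and $s_j\neq0$ for at most one test $j$. Call it \emph{plain} if moreover $s_0=\pm1$ and $s_j=0$ for all tests. Then
\[
\PP(s\text{ is not plain})\le2\alpha,\qquad \PP(s\text{ is not regular})\le CJ^2\alpha^6.
\]

\begin{proposition}\label{prop:core}
Let $U=\frac12(Jq^7+q^5)-\frac32$, and let $J$ be large.
\begin{itemize}
\item[(a)] If $\nu=\nu_\beta$, there is a mechanism with $\Prof\ge U-J^{-6}$, $|p_1|+|p_2|\le q^9$ and $\viol=0$, in which $y_A,y_{A'},y_B,y_{B'}\le1/2$. For regular $s$ it has $\uns=0$. For plain $s$ it has
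\[
y_A=y_{A'}=\tfrac12\one\{s_0+s_A<0\},\qquad y_B=y_{B'}=\tfrac12\one\{s_0+s_A>0\}.
\]
\item[(b)] If $\nu=\nu_*$, then $\Prof<U-J^{-4}$ for every mechanism satisfying
\begin{equation}\label{eq:tol}
\EE\,\spr_A,\ \EE\,\spr_B\le q^{-21},\qquad \EE\,\uns\le\alpha^4q^{-21},\qquad \EE\,\viol\le\alpha^{18}q^{-21}.
\end{equation}
\end{itemize}
\end{proposition}

\noindent
Lemma~\ref{lem:chain} and Proposition~\ref{prop:core} are proved in Section~\ref{sec:aux}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $\delta=J^{-4}$. We modify the core market in a bounded number of steps, none of which depends on $\nu$. Along the way we keep a \emph{target}, initially $U$, and for each $\beta$ a \emph{good mechanism}, initially that of Proposition~\ref{prop:core}(a). At each step, $H$ bounds the size of the current market, the total absolute payment of the good mechanisms, and the absolute value of the target plus one.

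Whenever we apply Lemma~\ref{lem:tie}, we take $\theta=\delta/(700kH)$, add $K$ to the target, and update the good mechanisms by part (b). Each parameter will be polynomial in the earlier ones, so all sizes are $J^{O(1)}$.

\emph{Step 1: the spread on $B$.} Apply Lemma~\ref{lem:tie} to bidder 2 and the group $\{B,B'\}$, with $\Lambda=200Hq^{21}$. In the fallback, bidder 1 is paid $H$ and chooses $\lambda\in\{0,\frac12\}$. He receives
\[
x_0=x_j=\lambda,\quad x_A=\tfrac12+\lambda,\quad x_B=x_{j^+}=0,\quad x_{j^-}=1.
\]
Bidder 2 receives all of $B,B',E$, and $\frac12-\lambda$ of both $A$ and $A'$. The fallback has $\viol=\uns=0$. A plain type chooses $\lambda=\frac12\one\{s_0+s_A>0\}$, so the new good mechanism still has $\spr_A=0$ when $s$ is plain. It also keeps $y_A,y_{A'}\le1/2$.

\emph{Step 2: the spread on $A$.} Apply the lemma to bidder 2 and the group $\{A,A'\}$, with $\Lambda=200Hq^{21}$. In the fallback, bidder 1 gets nothing and bidder 2 gets $A,A',B,B',E$. This fallback also has $\viol=\uns=0$.

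\emph{Step 3: the unsold amount.} No size or parameter so far depends on $\alpha$. Choose $\alpha=J^{-O(1)}$ so small that $200H\alpha\le q^{-21}$, that $2\alpha K\le\delta/100$ for the two constants $K$ above, and that $J^3\alpha\le\delta$. Add the bonus $\alpha^{-5}$ on $A$ and $B$ for both bidders, and add $2\alpha^{-5}$ to the target. Relative to the target, this subtracts $\alpha^{-5}\EE\,\uns$ from the profit. For the good mechanisms the loss is $O(J^2\alpha)\le\delta/100$.

\emph{Step 4: encoding the inequalities.} Consider equations stating that a sum of at most three variables in $[0,1]$, with repetitions allowed, equals $1$. With auxiliary variables they express the constant $1$, complements ($\chi+\bar\chi=1$), sums ($\chi_1+\chi_2+\bar\chi_3=1$), and hence halving. Take an inequality from \eqref{eq:C1}--\eqref{eq:C3} and move terms so that all coefficients are positive. Divide by a fixed power of two so that both sides stay in $[0,1]$, and add a slack variable. In this way we obtain $O(J)$ equations. They can be solved exactly if $\viol=0$, and for any values of the auxiliary variables, $\viol$ is at most a constant times the sum of their errors.

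Add one item for each equation and one \emph{link} item for each occurrence of a variable in an equation. Add the following \emph{helper} bidders, all of whose values are $0$.
\begin{itemize}
\item Each variable $\chi$ has a helper whose group consists of the link items of $\chi$. If $\chi$ is the allocation of an original item, the group contains that item too.
\item Each occurrence has a helper whose group consists of its link item and its equation item.
\end{itemize}
Helpers are eligible only for their groups. For every item in some group, add a bonus $\Lambda=H\alpha^{-18}q^{22}$ for all eligible bidders, and add $\Lambda$ to the target. Relative to the target, this subtracts $\Lambda$ times the expected unsold amount of these items.

A good mechanism solves the equations at each profile. Free of charge, it gives the helper of $\chi$ the amount $1-\chi$ of each item in his group, and gives each helper of an occurrence of $\chi$ the amount $\chi$. All these items are then fully allocated, and every helper has spread $0$. Conversely, take any mechanism, and define each auxiliary variable as one minus its helper's allocation of a fixed item of his group. Reading the equations through the link items gives
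\begin{equation}\label{eq:violbound}
\viol\le CJ\big(\text{unsold amount of the items in groups}+\text{sum of the helpers' spreads}\big).
\end{equation}

\emph{Step 5: the helpers' spreads.} Split the helpers into four classes: those of variables, and those of first, second and third occurrences within an equation. In each class the groups are disjoint. Apply Lemma~\ref{lem:tie} to the classes in turn, using (b2) and $\Lambda=H\alpha^{-18}q^{22}$. In the good mechanisms, the helpers of the classes not yet treated continue to pay nothing and to have spread $0$.

\emph{The gap.} The final market has $O(J)$ bidders and items, and for $\nu=\nu_\beta$ the good mechanism has profit at least the target minus $\delta/4$. Suppose that for $\nu=\nu_*$ some mechanism has profit at least the target minus $\delta/2$. Undo the steps in reverse order. For the six applications of Lemma~\ref{lem:tie} use part (a), and for Step 4 discard the helpers, whose payments are nonpositive by IR. The profit stays above the current target minus $\delta$.

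At each step the profit in the earlier market is at most $H$, so the quantity penalized with weight $\Lambda$ (or $\alpha^{-5}$) has expectation at most $2H/\Lambda$ (or $2H\alpha^5$). Each later restriction to an event $\Omega$ at most doubles this expectation, since $\PP(\Omega)\ge1/2$ and removing types does not increase a spread. By our choice of weights and \eqref{eq:violbound}, we arrive at a mechanism for the core market that satisfies \eqref{eq:tol} and has profit at least $U-\delta$. This contradicts Proposition~\ref{prop:core}(b).

Lemma~\ref{lem:normal} now gives product priors $D^\beta$ and $D^*$, and a number $g=J^{-O(1)}$, with $\OPT(D^\beta)\ge\OPT(D^*)+3g$ for all $\beta$. Distinct atoms of their marginals are at least $2^{-O(J)}$ apart. By Proposition~\ref{prop:robust}, if $C$ is large and $\sigma\le2^{-CJ}$, then
\begin{equation}\label{eq:gap}
\OPT(D^\beta_\sigma)\ge\OPT(D^*_\sigma)+2g.
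\end{equation}

\emph{The learner.} Draw $\beta$ uniformly and run the algorithm on $D^\beta_\sigma$. Condition on its random choices and on the samples, both before and after the noise. This fixes $M$ and at most $2^{J/2}+2$ values of $\beta$. The other values remain independent and uniform. By Remark~\ref{rem:basic}(b) we may assume that the total payment of $M$ lies in $[0,m]$.

The revenue is an affine function of $\nu$, to which each tag contributes a term in $[0,m2^{-J}]$ depending only on $\beta(t)$. Hence $\Rev(M,D^\beta_\sigma)$ has conditional variance at most $m^22^{-J}$ and conditional mean at most
\[
\Rev(M,D^*_\sigma)+m(2^{J/2}+2)2^{-J}.
\]
By Chebyshev's inequality it is at most $\OPT(D^*_\sigma)+g$ with probability at least $0.99$. This remains true for some fixed $\beta$, and \eqref{eq:gap} completes the proof.
\end{proof}

\section{Case II: larger noise}

The priors above have structure at exponentially small scales. Once noise removes that structure, exact truthfulness becomes learnable. Call a product prior \emph{$B$-smooth} if each marginal has a density whose total variation on $\RR$ is at most $B$. For $\sigma\le1$, every $D_\sigma$ is $(3/\sigma)$-smooth, because its marginals are mixtures of unimodal densities bounded by $3/(\sigma\sqrt{2\pi})$.

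\begin{theorem}\label{thm:upper}
There is an algorithm which, given $\poly(n,m,B,1/\eps,\log(1/\delta))$ samples from a $B$-smooth product prior $D$, returns with probability at least $1-\delta$ an exactly DSIC and IR mechanism of revenue at least $\OPT(D)-\eps$.
\end{theorem}

\noindent
For a given small $\sigma$, take $J=\lfloor C^{-1}\log_2(1/\sigma)\rfloor$ in Theorem~\ref{thm:lower}. Then $n$, $m$ and $1/\eps$ are polylogarithmic in $1/\sigma$, and the two theorems show that the sample complexity over the priors $D_\sigma$ is $\sigma^{-\Theta(1)}$. The proof of Theorem~\ref{thm:upper} uses the following lemma, proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:smooth}
Let $M$ be IR and $\eta$-DSIC with $0<\eta\le1/n$, and let $h>0$. There is a DSIC and IR mechanism $M_h$, depending only on $M$, $\eta$ and $h$, such that for every $B$-smooth product prior $D$,
\[
\Rev(M_h,D)\ge\Rev(M,D)-Cn\big(m^2Bh+m\sqrt{\eta/h}+\eta\big).
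\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume $\eps\le1$. For a large constant $C'$, let $h=\eps/(C'nm^2B)$ and $\eta=h\,(\eps/(C'nm))^2$. Learn $M$ by Proposition~\ref{prop:GW} and return $M_h$.
\end{proof}

\section{Worked example}

We illustrate Lemma~\ref{lem:tie} with one bidder and two items. Take $\theta=1/4$ and $\Delta=18$, so that \eqref{eq:ci} gives $c_1=7$. With the bonus included, each item is worth $7$ with probability $3/4$ and $25$ with probability $1/4$.

Selling the bundle at price $14$ earns $14$, and the lowest type receives both items. Selling it at price $32$ earns $32\cdot\frac7{16}=14$, and the lowest type receives neither. By mixing, the seller can give that type any common amount of the two items at no cost. Unequal amounts are costly: posting the price $7$ for one item and $25$ for the other earns only $13.25$. The lowest type therefore acts as a single variable that appears in two supply constraints. This is how the helpers carry linear equations inside an additive auction.

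\section{Auxiliary proofs}\label{sec:aux}

We prove the remaining statements in the order in which they appeared.

\begin{proof}[Proof of Proposition~\ref{prop:robust}]
Let $\gamma=2nm\sqrt\sigma/\varrho^2$. We may assume $\gamma<1$. The mechanism $Q$ with $x_i=v_i/n$ and $p_i=\|v_i\|_2^2/(2n)$ is IR and $\frac1{2n}$-strongly implementable. Running $Q$ with probability $\gamma$ thus adds a margin of at least $m\sqrt\sigma$ between distinct types in the support of $D$, and costs at most $\gamma m$ in revenue.

For one direction we follow the truncation argument of~\cite{DNW22}. Take a mechanism for $D$ with nonnegative payments and mix it with $Q$ in this way. Treat each report within $\ell_\infty$ distance $\sqrt\sigma$ of a type in the support as that type, and pay each bidder $m\sqrt\sigma$. This neighborhood of the support consists of disjoint boxes. Moving within a box changes the difference of the utilities of two options by at most $m\sqrt\sigma$, so the mechanism is DSIC and IR there. Extend it by Remark~\ref{rem:basic}(a). The noise leaves the boxes with probability at most $6nme^{-1/(2\sigma)}$, which gives the lower bound on $\OPT(D_\sigma)$.

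For the other direction, take a mechanism for $D_\sigma$ and let the seller add the noise to the reports. The noise moves a type by at most $3m\sigma\le m\sqrt\sigma$ in expected $\ell_1$ norm. The result is therefore $m\sqrt\sigma$-DSIC, with utilities at least $-m\sqrt\sigma$. The same mixing and subsidy make it DSIC and IR on the support of $D$, and we extend it as before.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Multiply the values of $D$ by $2H$. Given a mechanism for the market, raise $p_i$ by $\sum_e(b_{ie}+H)x_{ie}$, which leaves the utility of every option unchanged. Sell the remainder to the new bidder at price $H$ per unit, and apply Remark~\ref{rem:basic}(a). The revenue is $\Prof+mH$. Conversely, given a mechanism for $D$, discard the ineligible allocations, which have value zero, and undo the change of payments. By IR, the new bidder pays at most $H$ per unit of the remainder, so the revenue is at most $\Prof+mH$.
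\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tie}]
(a) Fix $i\in I$, the reports of the others, and an old type $v$ of $i$. Drop the index $i$ and let $g=|G|$. For $\xi\in\{0,1\}^G$ with $\xi_e=0$, put
\[
d_e(\xi)=\big(u(v,\xi+\one_e)-u(v,\xi)\big)/\Delta,
\]
so that $x_e(v,\xi)\le d_e(\xi)\le1$ by DSIC. Differentiating $\EE_\xi u$ in the Bernoulli parameter (the Margulis--Russo formula) gives
\[
\EE_\xi u(v,\xi)-u(v,0)=\Delta\sum_e\sum_{\xi:\,\xi_e=0}d_e(\xi)\int_0^\theta\tau^{|\xi|}(1-\tau)^{g-1-|\xi|}\,d\tau.
\]
Consider
\[
N=\EE_\xi\Big[\sum_{e\in G}(c+\Delta\xi_e)x_e(v,\xi)-u(v,\xi)\Big]+u(v,0).
\]
Bound $x_e(v,\xi)$ by $1$ if $\xi_e=1$ and by $d_e(\xi)$ otherwise. By \eqref{eq:ci} we have $c(1-\theta)^g=\Delta\int_0^\theta(1-\tau)^{g-1}d\tau$. In the resulting bound, the coefficient of $d_e(\xi)$ with $|\xi|=a$ is therefore
\[
\gamma_a=\Delta\int_0^\theta(1-\tau)^{g-1}\Big[\Big(\frac\theta{1-\theta}\Big)^a-\Big(\frac\tau{1-\tau}\Big)^a\Big]d\tau.
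\]
Thus $\gamma_0=0$, all $\gamma_a\ge0$, and $\gamma_1\ge\Delta\theta^2/4=\Lambda$. The bound equals $gc$ when all $d_e(\xi)=1$. Keeping the slack at $\xi=0$, whose coefficient is $c(1-\theta)^g\ge\Lambda$, we get
\[
N\le gc-\Lambda\Big[\sum_e\big(d_e(0)-x_e(v,0)\big)+\sum_{e\ne e'}\big(1-d_e(\one_{e'})\big)\Big].
\]
For $e\neq e'$, the identity $d_{e'}(0)+d_e(\one_{e'})=d_e(0)+d_{e'}(\one_e)$ gives $d_{e'}(0)\le d_e(0)+1-d_e(\one_{e'})$. The type $(v,\one_{e'})$ may report $(v',0)$ for any old type $v'$, which gives $d_{e'}(0)\ge x_{e'}(v',0)-2H/\Delta$. So the bracket is at least $\spr-2H/\Delta$, where the spread is taken over the types with $\xi=0$. Hence $N\le gc-\Lambda\,\spr+\theta^2H/2$.

The profit in the new market equals $\sum_{i\in I}\EE N_i+\EE W$, where
\[
W=\sum_{i\in I}\big(\la v_i,x_i\ra-u_i(v_i,0)\big)+\sum_{i\notin I}p_i+\sum_{i,e}b_{ie}x_{ie}
\]
is formed with the old values and bonuses. By IR we have $W\le H$, and $\EE[W\mid\Omega]$ is the profit of the restricted mechanism. If $X$ denotes the left side of the claim, then
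\[
V\le\PP(\Omega)X+\PP(\Omega^c)H+k\theta H.
\]
The claim follows because $\PP(\Omega^c)\le k\theta\le1/2$ and $|V|\le H$.

(b1) Given the reports of the others, let $\bar x\le1/2$ be the largest amount of an item of $G$ in any option of $i$. Add one option: the fallback allocation at price $\Delta(1-\bar x)-3H$. A type with $\xi=0$ would get utility at most $4H-\Delta/2<0$ from it. A type with $|\xi|=a\ge1$ gets at least $2H+\Delta(a-1+\bar x)$ from it, and at most $2H+\Delta a\bar x$ from an old option. So the mechanism that uses $M$ on $\Omega$ and the fallback off $\Omega$ is DSIC and IR.

On $\Omega$ the new bonus brings in at least $gc\bar x-gc\one\{\spr>0\}$, and off $\Omega$ it brings in $gc$. By \eqref{eq:ci},
\begin{equation}\label{eq:neutral}
(1-\theta)^g\,gc\,\bar x+\big(1-(1-\theta)^g\big)\big(\Delta(1-\bar x)+gc\big)=gc.
\end{equation}
The remaining terms contribute at least $\PP(\Omega)\Prof(M)-5H\,\PP(\Omega^c)$, which proves the claim.

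(b2) If $\xi_{i'}\ne0$ for some other $i'\in I$, let the first option of $i$ be empty. Otherwise let it be his option in $M$. Let $\bar x$ be the largest amount of an item of $G_i$ in this option, and let his second option be $G_i$ at price $\Delta(1-\bar x)$. He weakly prefers the first if $\xi_i=0$ and the second otherwise. The outcome is feasible because the groups are disjoint. Apply \eqref{eq:neutral} to each member of $I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
(a) If $t$ blocks $\mu_j$, then $a_j$ does not depend on $f$. Otherwise it suffices to show that $z_t-z_{t'}$ is outside the closed interval between $\mu_j$ and $2\mu_j$. This is clear if $t'=t$. If the tags first differ at digit $i$, then $(2t_i-1)(z_t-z_{t'})\in[\frac{98}{99}\ell_i,\frac{100}{99}\ell_i]$. Were $z_t-z_{t'}$ in that interval, $t$ would block $\mu_j$.

(b) For $\ell_{J+1}/2\le|g|\le r$, choose a test value $\mu(g)$ with $g/\mu(g)\in[\frac65,\frac32]$. Then $g$ lies between $\mu(g)$ and $2\mu(g)$, at distance at least $|g|/6$ from both.

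Let $z=\omega(t,0)$, let $|g|\le r$, and put $h=\max\{|g|,\ell_{J+1}/2\}$. We claim that there is a $w$ of the required form such that $g'=z+g-w$ satisfies
\[
|w-z|\le2h,\qquad h\le|g'|\le3h,\qquad t\text{ does not block }\mu(g').
\]
There are three cases.
\begin{itemize}
\item If $|g|<\ell_{J+1}/2$, take $w=\omega(t,1)=z+\ell_{J+1}$. Then $|\mu(g')|\le1.25\,\ell_{J+1}$, which is too small to be blocked.
\item If $|g|\ge\ell_{J+1}/2$ and $\mu(g)$ is not blocked, take $w=z$.
\item If digit $i$ blocks $\mu(g)$, then $(2t_i-1)g\in[0.588\,\ell_i,1.53\,\ell_i]$. Flip that digit, so that $w=z-(2t_i-1)\ell_i$. Then $|g'|=|g|+\ell_i$ and $|\mu(g')|\in[1.05\,\ell_i,2.11\,\ell_i]$, which no digit blocks.
\end{itemize}
In each case, $z+g$ lies between $w+\mu(g')$ and $w+2\mu(g')$, at distance at least $h/6$ from both.

Put $g_0=r$ and $g_{k+1}=g_k-h_k/12$, where $h_k=\max\{|g_k|,\ell_{J+1}/2\}$. Stop at the first index $L$ with $g_L\le-r/2$. Then $L=O(J)$, and $L$ does not depend on $t$. Let $w_k$ and $\mu_{j_k}$ be given by the claim for $g_k$. The two ends fall in the second case, which gives the bounds on $\mu_{j_0}$ and $\mu_{j_L}$.

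Since $\mu_{j_k}$ is not blocked, we can choose $o_{j_k}$ so that $w_k+a_{j_k}(t,f)\mu_{j_k}$ takes its smaller value when $f=k\bmod2$. For this $f$, pair $k$ has score at most $z+g_k-h_k/6$, and pair $k+1$ has score at least $z+g_{k+1}$. The difference is at least $h_k/12$, while the numerator on the right side of (b) is at most $5(h_k+h_{k+1})\le11h_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}(a)]
\emph{Bidder 1.} Given coefficients $a_j\in\{1,2\}$ and a threshold $z\in[-\zeta,\zeta]$, let him abstain or choose $\lambda\in\{0,\frac12\}$. In the latter case he pays $-2+\zeta+\lambda z$ and receives
\[
x_0=\lambda,\quad x_A=\tfrac12+\lambda,\quad x_B=1-\lambda,\quad x_j=a_j\lambda,\quad x_{j^+}=a_j-1,\quad x_{j^-}=2-a_j.
\]
All options satisfy \eqref{eq:C1}. A regular type has nonnegative utility for $\lambda=0$, and we let him participate. His choice is governed by the sign of
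\[
S+\sum_ja_js_j-z,\qquad\text{where } S=s_0+s_A-s_B.
\]
The parameters depend on $c$ as follows.
\begin{itemize}
\item If $c_A$ and $c_B$ are both zero or both positive, call $c$ \emph{balanced}. Use $a_j=a_j(t,f)$ and $z=z_t$. Break ties toward $\lambda=0$ if $t=(0,\dots,0)$, and toward $\lambda=\frac12$ otherwise.
\item If $c_A=0<c_B$, choose each $a_j$ to maximize $a_j\mu_j$, let $z=-\zeta$, and break ties toward $0$. Call the resulting choice $\lambda^+(s)$.
\item If $c_B=0<c_A$, choose each $a_j$ to minimize $a_j\mu_j$, let $z=\zeta$, and break ties toward $\frac12$. Call the resulting choice $\lambda^-(s)$.
\end{itemize}
For regular $s$, either $|S|\ge1/2$ or $S$ is an atom of $\nu_\beta$. By Lemma~\ref{lem:chain}(a), the choice in the balanced case does not depend on $f$, so we may denote it by $\lambda_t(s)$. By construction, $\lambda^-(s)\le\lambda_t(s)\le\lambda^+(s)$ for all $t$. For plain $s$, the number $s_0+s_A$ is odd, $S$ has the same sign, and $|S|\ge\zeta$. All these choices then equal $\frac12\one\{s_0+s_A>0\}$.

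\emph{Bidder 2.} If $s$ is not regular, he receives only $y_E=1$ and $y_{A'}=y_{B'}=\frac12$, and pays $-q^5$. If $s$ is regular, he receives
\[
y_A=y_{A'}=\tfrac12-\lambda,\quad y_B=y_{B'}=\lambda,\quad y_{T_i}=t_i,\quad y_F=f,\quad y_E=\one\{c\text{ is not balanced}\}.
\]
Thus \eqref{eq:C2} and \eqref{eq:C3} hold always, and the allocation has the stated properties.

For plain $s$ he pays $q^7\sum_it_i+q^5f-q^5y_E$. This is DSIC and IR, since $y_A$ and $y_B$ do not depend on his report. For the other regular $s$ he pays $q^7\one\{\lambda\ne\lambda_t(s)\}-q^5y_E$. The tag items are now free, so reporting a false tag loses at least $q^7$ in value. We check the two kinds of types.
\begin{itemize}
\item A balanced type can change $\lambda$ only by a false tag or by paying the surcharge. Either costs at least $q^7$, and the gain is at most $Lq^6/2<q^7$.
\item An unbalanced type already has his preferred value of $\lambda$ among all options. He can save at most the surcharge $q^7$, and only by a false tag or by a change of $\lambda$, which costs at least $q^8/2$.
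\end{itemize}
IR holds because the balanced option with his own tag and flag has nonnegative utility.

\emph{Profit.} Bidder 1 pays at least $-2$. All his values are usual with probability $1-O(J/q)$, and then $\lambda=\frac12$. Bidder 2 pays $\frac12(Jq^7+q^5)-O(1/q+\alpha Jq^7)$ in expectation. So the profit is at least $U-O(J/q)\ge U-J^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}(b)]
Suppose that \eqref{eq:tol} holds and that $\Prof\ge U-r^2$. We show that $\lambda$ is nearly nondecreasing along the chain of Lemma~\ref{lem:chain}(b), although it is bounded away from $0$ at the start and close to $0$ at the end.

\emph{Step 1: the tag and flag are allocated correctly.} Let
\[
d=\sum_i|y_{T_i}-t_i|+|y_F-f|+y_E.
\]
Call $c$ \emph{low} if $c_A=c_B=0$. This has probability $q^{-12}$. A type $c$ may report the low type $c'$ with the same tag and flag. Together with IR for $c'$, this gives
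\[
p_2(s,c)\le q^7\sum_it_i+q^5f-q^5d(s,c)+2q^8(\spr_A+\spr_B)(s,c').
\]
Hence
\begin{equation}\label{eq:p2}
\EE p_2\le\tfrac12(Jq^7+q^5)-q^5\EE d+4/q.
\end{equation}
Since $\EE(p_1+\lambda)\le\EE\|s\|_1+1=O(1)$, it follows that $\EE d=O(q^{-5})$.

\emph{Step 2: the allocation at reference types.} Define three types by their coordinates $(s_0,s_A,s_B)$, all other values being zero:
\[
\kappa_0=(-1,-2,-1+\zeta),\qquad\kappa_1=(1,0,1-\zeta),\qquad\kappa_2=(-1,2,1-\zeta).
\]
The usual type is $\kappa_1$. The \emph{reference types} are $\kappa_0$, $\pm\kappa_1$, $\pm\kappa_2$ and $\kappa_1+r^{-1}\one_{j^\pm}$. Each has probability at least $q^{-3}/2$.

Each inequality in \eqref{eq:C1} reads $\la b,x\ra\le0$ for a vector $b$ with at most three nonzero entries, all in $\{\pm1,\pm2\}$. Its \emph{probe} is the type obtained from $\kappa_1$ by replacing those coordinates with the entries of $2b/r$. A probe has probability at least $\alpha^{18}/2$. Put
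\begin{align*}
e_0(c)&=\zeta+\sum_{s\text{ reference}}(\viol+\uns+\spr_A+\spr_B)(s,c),\\
e(c)&=e_0(c)+\sum_{s\text{ reference}}d(s,c)+\sum_{s\text{ probe}}\viol(s,c).
\end{align*}
By \eqref{eq:tol} and Step 1,
\begin{equation}\label{eq:ebound}
\EE\,e(c)=O(q^{-2}),\qquad\EE[e_0(c)\mid c\text{ is low}]=O(q^{-6}).
\end{equation}
At a reference type, \eqref{eq:C3}, the spreads and the supply constraints give
\begin{equation}\label{eq:onesided}
x_A\le\tfrac12+\lambda+e_0(c),\qquad x_B\le1-\lambda+e_0(c).
\end{equation}
Using also $\uns$ and $y_E$, we get at the same types
\begin{equation}\label{eq:twosided}
x_A=\tfrac12+\lambda+O(e(c)),\qquad x_B=1-\lambda+O(e(c)).
\end{equation}

\emph{Step 3: the allocation at chain types.} A \emph{chain type} is a type $s=w\one_0+\mu_j\one_j$ with $w$ an atom of $\nu_*$. It has $\|s\|_1\le2r$. We claim that for every chain type and every $c$,
\begin{equation}\label{eq:pinned}
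|x_A-\tfrac12-\lambda|+|x_B-1+\lambda|+\max_j|x_j-a_j(t,f)\lambda|=O(r+e(c)).
\end{equation}
For any type $\kappa$, \eqref{eq:mono} gives
\begin{equation}\label{eq:kappa}
\la x(s,c),\kappa\ra\le\la x(\kappa,c),\kappa\ra+2r.
\end{equation}
Take $\kappa=\pm\kappa_1,\pm\kappa_2$ and use \eqref{eq:twosided}. At $s$ we find $\lambda+x_B=1$ and $-\lambda+2x_A+x_B=2$, up to errors $O(r+e(c))$. This bounds the first two terms in \eqref{eq:pinned}.

Next, \eqref{eq:mono} between $s$ and the probes shows that \eqref{eq:C1} holds at $s$ up to $O(r+e(c))$. If $a_j(t,f)=1$, then \eqref{eq:C2} gives $x_{j^+}\le e(c)$ at $\kappa_1+r^{-1}\one_{j^+}$. By \eqref{eq:mono}, $x_{j^+}=O(r+e(c))$ at $s$. If $a_j(t,f)=2$, the same holds for $x_{j^-}$. This proves \eqref{eq:pinned}.

Adding \eqref{eq:kappa} for $\kappa_1$ and $\kappa_2$, and using only \eqref{eq:onesided}, also gives
\begin{equation}\label{eq:sum}
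(x_A+x_B)(s,c)\le\tfrac32+O(r+e_0(c)).
\end{equation}

\emph{Step 4: bidder 2 cannot be excluded.} Let $s$ be a chain type, let $c_A,c_B>0$, and let $c'$ be any low type. Then $c-c'$ is within $3Jq^7$ of $q^8(\one_A+\one_B)$ in $\ell_1$ norm. By \eqref{eq:mono} and \eqref{eq:sum},
\[
(y_A+y_B)(s,c)\ge(y_A+y_B)(s,c')-3J/q\ge\tfrac12-\uns(s,c')-O(r+e_0(c')).
\]
Averaging over the low types yields
\begin{equation}\label{eq:served}
(y_A+y_B)(s,c)\ge\tfrac12-\psi(s)-O(r),\qquad\psi(s):=\EE[\uns(s,c')\mid c'\text{ is low}].
\end{equation}
The error here does not depend on $c$. This is what lets us use profiles of exponentially small probability.

\emph{Step 5: following the chain.} For each tag $t$, let $s^k=w_k\one_0+\mu_{j_k}\one_{j_k}$ be given by Lemma~\ref{lem:chain}(b). Let $c^k$ have tag $t$, flag $k\bmod2$, and values $q^8$ for $A$ and $q^8+kq^6$ for $B$. Write $e_k=e(c^k)$, and let $\EE_t$ denote the average over tags. For every nonnegative function $\phi$,
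\begin{equation}\label{eq:avg}
\EE_t\,\phi(c^k)\le4(L+1)\,\EE\,\phi(c).
\end{equation}
A chain type has probability at least $\alpha^4q^{-1}2^{-J-2}$, and for fixed $k$ it equals $s^k$ for at most $J+1$ tags. Therefore
\[
\EE_t\,\psi(s^k)\le4(J+1)\,q\,\alpha^{-4}\cdot q^{12}\,\EE\,\uns\le r.
\]

Apply \eqref{eq:mono} to $s^k$ and $s^{k+1}$, with bidder 2 reporting $c^k$. By \eqref{eq:pinned} and Lemma~\ref{lem:chain}(b),
\[
\lambda(s^k,c^k)\le\lambda(s^{k+1},c^k)+O(r+e_k).
\]
Now let $s=s^{k+1}$. Applying \eqref{eq:mono} to $c^k$ and $c^{k+1}$ gives $y_B(s,c^k)\le y_B(s,c^{k+1})+2/q$. By \eqref{eq:pinned}, \eqref{eq:served} and the supply constraints,
\begin{align*}
\lambda(s,c^k)&\le\tfrac12-y_A(s,c^k)+O(r+e_k)\\
&\le y_B(s,c^{k+1})+\psi(s)+O(r+e_k)\\
&\le\lambda(s,c^{k+1})+\psi(s)+O(r+e_k+e_{k+1}).
\end{align*}
Sum over $k$ and average over $t$. Since $\EE_te_k=O(Jq^{-2})$ and $Lr=O(1/J)$, we obtain
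\begin{equation}\label{eq:ends}
\EE_t\,\lambda(s^0,c^0)\le\EE_t\,\lambda(s^L,c^L)+O(1/J).
\end{equation}

\emph{Step 6: the ends of the chain.} Fix $c$, suppress it from the notation, and let $s^0,s^L$ belong to its tag. By \eqref{eq:twosided}, $\la x(\pm\kappa_1),\kappa_1\ra=1+O(e)$. The type $\kappa_1$ may report $-\kappa_1$, so $p_1(\kappa_1)\le p_1(-\kappa_1)+O(e)$. Both types may report any $s$, and adding these two constraints gives $p_1(\kappa_1)+p_1(-\kappa_1)\le2p_1(s)+O(e)$. Thus
\begin{equation}\label{eq:cheap}
p_1(\kappa_1)\le p_1(s)+O(e)\qquad\text{for every type } s.
\end{equation}

The type $s^L$ may report $\kappa_0$. By IR for $\kappa_0$, \eqref{eq:twosided} and \eqref{eq:C1},
\[
u_1(s^L)\ge\la x(\kappa_0),s^L-\kappa_0\ra\ge2+2\lambda(\kappa_0)-r\,x_{j_L}(\kappa_0)-O(e)\ge2-O(e).
\]
Hence $p_1(s^L)\le-2-\frac r3x_{j_L}(s^L)+O(e)$. Also $\lambda(\kappa_1)\le\frac12+O(e)$, because $x_A\le1$. With \eqref{eq:cheap} this gives
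\[
p_1(\kappa_1)+\lambda(\kappa_1)\le-\tfrac32-Z+O(e),\qquad Z:=\tfrac r3\,x_{j_L}(s^L)+|\tfrac12-\lambda(\kappa_1)|.
\]
The types $s\ne\kappa_1$ have total probability $O(J/q)$, and by IR they contribute at most $O(J/(qr))=O(J^{-5})$ to $\EE(p_1+\lambda)$. By \eqref{eq:p2},
\[
U-r^2\le\Prof\le U-\tfrac12\EE Z+O(J^{-5}),
\]
so $\EE Z=O(r^2)$. By \eqref{eq:avg} and \eqref{eq:pinned},
\[
\EE_t\,\lambda(s^L,c^L)=O(Jr)=O(1/J),\qquad\EE_t\,\lambda(\kappa_1,c^0)\ge\tfrac12-O(1/J).
\]

Finally, $s^0$ may report $\kappa_1$. By \eqref{eq:cheap} we get $\la x(s^0)-x(\kappa_1),s^0\ra\ge-O(e)$, and so
\[
x_{j_0}(s^0)\ge x_{j_0}(\kappa_1)-O(e/r)\ge\lambda(\kappa_1)-O(e/r).
\]
By \eqref{eq:pinned}, $\EE_t\,\lambda(s^0,c^0)\ge\frac14-O(1/J)$. For large $J$ this contradicts \eqref{eq:ends}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Replace $p_i(v)$ by $p_i(v)-p_i(0,v_{-i})-\eta$. This keeps $M$ IR and $\eta$-DSIC, loses at most $n\eta$ in revenue, and makes $p_i\ge-2\eta$. Extend $M$ to $\RR^{nm}$ as in Remark~\ref{rem:basic}(a), giving a bidder outside the cube an option within $\eta$ of his best. By the Jankov--von Neumann selection theorem, the extension can be taken Lebesgue measurable. The total payment lies in $[-2,m]$ everywhere.

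Let $w_i(v)$ be the supremum of the utility of $v_i$ over his options, including abstention. It is nonnegative, and convex in $v_i$ with partial derivatives in $[0,1]$. Moreover $u_i\le w_i\le u_i+\eta$. Let a bar denote convolution with $\sN(0,h^2I_{nm})$, and put
\[
X_i=\nabla_{v_i}\bar w_i,\qquad P_i=\la v_i,X_i\ra-\bar w_i.
\]
Since $\bar w_i$ is nonnegative and convex in $v_i$, the pair $(X,P)$ satisfies the DSIC and IR constraints exactly.

It remains to restore feasibility. For every real $a$ and item $e$,
\[
\bar w_i(v+a\one_{ie})\ge\bar w_i(v)+a\,\bar x_{ie}(v)-\eta.
\]
The second derivative of $\bar w_i$ in this direction is at most $1/h$. Taking $a=\pm\sqrt{2\eta h}$ gives $|X_{ie}-\bar x_{ie}|\le\gamma:=\sqrt{2\eta/h}$. So $\sum_iX_{ie}\le1+n\gamma$, and $M_h=(X,P)/(1+n\gamma)$ is a DSIC and IR mechanism. Its revenue is at most $m$, so the scaling loses at most $nm\gamma$.

On the cube we have $\bar w_i\le\la v_i,\bar x_i\ra-\bar p_i+mh+\eta$, whence $P_i\ge\bar p_i-m\gamma-mh-\eta$. Finally, the expectation of $\sum_i\bar p_i$ under $D$ is the revenue of the extended mechanism under $D\ast\sN(0,h^2I_{nm})$. That law is within total variation distance $nmBh$ of $D$. Since $B\ge2$ for any density supported in $[0,1]$, the losses add up to the stated bound.
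\end{proof}

\end{document}
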